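\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{propn}{Proposition}

\begin{document}

\title[Cubic NLS on $\R\times\T$ without decay]{Global well-posedness of the
cubic Schr\"odinger equation on $\R\times\T$ for bounded data without decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nonlinear Schr\"odinger equation, infinite energy, waveguide,
almost periodic data}
\subjclass[2020]{Primary 35Q55; Secondary 35B15}

\begin{abstract}
  We prove that the defocusing cubic Schr\"odinger equation on $\R\times\T$ is
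  globally well-posed for all smooth data with bounded derivatives. No decay,
  smallness or recurrence is assumed. The same holds on $\R^2$ for smooth data
  that are square integrable in one variable and merely bounded in the other.
  The main step is a lower bound for the lifespan that depends only on the mean
  energy per unit length.
\end{abstract}

\maketitle

This paper constructs global solutions of a two-dimensional nonlinear
Schr\"odinger equation from data that do not decay. Such data have infinite mass
and energy, and the equation has no speed limit. One must therefore rule out
that the nonlinearity creates faster and faster waves, which bring in an
infinite amount of energy from infinity in finite time. For the cubic equation
on the line this was recently done by means of complete integrability. The
equation treated here is not integrable, and the only conservation laws we use
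are those of mass and energy.

Let $Y$ be either $\T=\R/2\pi\Z$ or $\R$. We study
\begin{equation}
  i\partial_t u+\Delta u=F(u):=|u|^2u,\qquad u(0)=u_0,
  \qquad (x,y)\in\R\times Y.
  \label{nls}
\end{equation}
We write $\|\cdot\|_p$ for the norm of $L^p(Y)$, so that $\|u\|_p$ is a function
of $t$ and $x$. The data belong to the Fr\'echet space $\B$ of smooth functions
$f$ with
\[
  \sup_{x\in\R}\|\partial_x^j\partial_y^kf(x,\cdot)\|_2<\infty
  \qquad\text{for all } j,k\ge0.
\]
When $Y=\T$, this is the space of all smooth functions that are bounded together
with each of their derivatives. Every $u_0\in\B$ has a unique solution
$u\in C^1([0,T^*);\B)$ on a maximal interval (Proposition~\ref{local}). Define
the energy density and the \emph{mean energy} by
\begin{gather*}
  e[f](x)=\int_Y\Big(|f|^2+|\nabla f|^2+\tfrac12|f|^4\Big)\,dy,\\
  \E(f)=\lim_{L\to\infty}\ \sup_{b\in\R}\ \frac1L\int_b^{b+L}e[f]\,dx,
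\end{gather*}
where $\nabla=(\partial_x,\partial_y)$. The limit exists by subadditivity. Our
main estimate says that this one number controls the lifespan.

\begin{thm}[Lifespan from the mean energy]
  For every $K\ge1$ there is $\tau(K)>0$ such that $T^*>\tau(K)$ whenever
  $u_0\in\B$ and $\E(u_0)<K$.
  \label{lifespan}
\end{thm}

\emph{Remark:} The time $\tau$ does not depend on any norm of $u_0$. In
particular, $u_0$ may carry an arbitrarily large energy on a unit interval.

The proof rests on three observations. First, the energy carried by
$x$-frequencies below $M$ moves with speed $O(M)$, up to a source term that is
at least quadratic in the higher frequencies. Second, a wave of frequency
$N\gg M$ passes through this slow energy only once. In unit time it meets an
amount $O(N)$ of it at speed $N$, so the integral of the slow energy density
along its path is $O(1)$, however much the energy has concentrated. These two
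facts lead to a regress, because the source at one frequency is controlled by
the same kind of estimate at a lower frequency. The third observation is that
the potential $|u|^2$ is bounded by the power $2/3$ of the energy density. This
makes the recursion between frequencies sublinear, and it closes without a small
parameter.

The first two observations have precedents. Bilinear estimates were derived from
local conservation laws by Planchon and Vega~\cite{PV}, and from
frequency-localized density-flux identities by Ifrim and Tataru~\cite{IT}.
Hern\'andez~\cite{Her} obtained a finite speed property for frequency-localized
free waves by averaging against polynomially decaying weights, and deduced the
bilinear Strichartz estimate from it. We use weights of that kind. Su and
Zhao~\cite{SZ} pair high-frequency mass with low-frequency energy, together with
an induction on frequency, for finite-mass solutions on $\R^3$;
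Lemma~\ref{crossing} is a pairing of the same type. The energy of a frequency
truncation is the basic object of the $I$-method~\cite{CKSTT}, and induction on
frequency is the method behind Dodson's long-time Strichartz
estimates~\cite{Dod}. Comparing the energy of a large region with the speed at
which energy can enter it goes back to Fritz and Dobrushin~\cite{FD}.

\subsection{Global Well-Posedness}
The Cauchy problem with bounded data was studied by Dodson, Soffer and
Spencer~\cite{DSS}. They obtained global solutions on the lattice and for a
regularized nonlinearity, and local solutions for the cubic equation on the
line. Klaus and Kunstmann~\cite{KK} treated $H^1$ perturbations of periodic
data. For the cubic equation on the line, the global problem was solved by
Kotani, Wang, Xu and Zhang~\cite{KWXZ} for data in $W^{5,\infty}$, and by
Klaus~\cite{Kl} for data in the modulation space $M^{\infty,1}$. Both proofs use
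the spectral theory that comes with integrability. Since the mean energy is
conserved, Theorem~\ref{lifespan} solves the problem on the two-dimensional
waveguide.

\begin{thm}[Global well-posedness]
  For every $u_0\in\B$, equation~\eqref{nls} has a unique solution
  $u\in C^1(\R;\B)$. It satisfies $\E(u(t))=\E(u_0)$, and $u_0\mapsto u$ is
  continuous from $\B$ to $C([-T,T];\B)$ for every $T$.
  \label{gwp}
\end{thm}

For $Y=\T$ this covers every smooth function on the plane that has bounded
derivatives of all orders and is periodic in one direction, after a rotation and
a rescaling. For $Y=\R$ it covers, for example, $u_0=f(x)g(y-b(x))$, where $g$
is Schwartz and $f$, $b'$ are bounded with all their derivatives. I know of no
earlier global result on $\R\times\T$ for general bounded data.

We do not treat data that are merely bounded in both directions of $\R^2$, nor
the waveguide $\R\times\T^2$. In the first case a wave of frequency $N$ has an
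amount $N^2$ of energy within reach. In the second the power $2/3$ is lost.

\subsection{Almost Periodic Data}
Oh~\cite{Oh1} proved local well-posedness for almost periodic data with summable
Fourier coefficients, and pointed out that the conserved mean energy does not
control the norms needed to iterate the local theory. He obtained global
solutions on the line for a class of limit periodic data~\cite{Oh2}. Local
results for quasi-periodic data in higher dimensions are due to
Schippa~\cite{Sch} and Xu~\cite{Xu}. Persistence of almost periodicity for the
cubic equation on the line is proved in~\cite{KWXZ}.

\begin{thm}[Almost periodic solutions]
  Let $Y=\T$, and let $u_0\in\B$ be almost periodic in the sense of Bohr. Then
  $u(t)$ is almost periodic for every $t\in\R$.
  \label{ap}
\end{thm}

This applies, for instance, to $A\cos x+B\cos(\theta x)+C\cos y$ with arbitrary
amplitudes and an arbitrary real $\theta$.

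\subsection{Plan of the Paper}
Section~\ref{s-prop} contains the local theory and the balance law for the
low-frequency energy. Section~\ref{s-lin} treats a linear wave that crosses a
slowly moving density. Theorem~\ref{lifespan} is proved in Section~\ref{s-life},
and Theorems~\ref{gwp} and~\ref{ap} are deduced in Section~\ref{s-app}.

\section{Properties of Bounded Solutions}
\label{s-prop}

All convolutions, Fourier multipliers and spectra refer to the variable $x$
alone. The letters $L,M,N$, with or without decorations, denote powers of $2$
that are at least $1$. Implicit constants in Sections~\ref{s-prop}
and~\ref{s-lin} are absolute unless a dependence is indicated.

\subsection{Local Existence}
Choose an even $\vartheta\in C_c^\infty(\R)$ with
$\sum_{n\in\Z}\vartheta(\xi-n)=1$, and let $\Box_n$ have symbol
$\vartheta(\xi-n)$. Let $X^k$ be the completion of $\B$ in the norm
\[
  \|f\|_{X^k}=\sum_{n\in\Z}\Big(\jb{n}^k\|\Box_nf\|_{L^\infty_xH^1_y}
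  +\|\Box_nf\|_{L^\infty_xH^{k+1}_y}\Big).
\]
These norms generate the topology of $\B$, and
\begin{equation}
  \|f\|_{X^0}\lesssim\|f\|_{L^\infty_xH^1_y}+\|\partial_x^2f\|_{L^\infty_xH^1_y}.
  \label{X0}
\end{equation}
The following is the standard local theory in modulation spaces~\cite{BO}, for
functions with values in $H^1(Y)$.

\begin{propn}
  Every $u_0\in\B$ has a unique maximal solution $u\in C^1([0,T^*);\B)$. It
  depends continuously on $u_0$ on compact subintervals. If $T^*<\infty$, then
  $\|u(t)\|_{X^0}$ is unbounded on $[0,T^*)$.
  \label{local}
\end{propn}
\begin{proof}
  The function $\Box_n(\Box_lf\,\Box_mg)$ vanishes unless $|n-l-m|\lesssim1$.
  Together with the product estimates in $H^{k+1}(Y)$, this gives
  \[
    \|fg\|_{X^k}\lesssim_k\|f\|_{X^k}\|g\|_{X^0}+\|f\|_{X^0}\|g\|_{X^k}.
  \]
  On the range of $\Box_n$, the operator $e^{it\partial_x^2}$ is convolution
  with a kernel whose $L^1$ norm is bounded for $|t|\le1$, uniformly in $n$ by
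  Galilean invariance. The operator $e^{it\partial_y^2}$ is unitary on every
  $H^k(Y)$. So $e^{it\Delta}$ is a strongly continuous group on $X^k$.

  Picard iteration now gives existence, uniqueness and locally Lipschitz
  dependence in each $X^k$. By the product estimate and Gronwall's inequality,
  the $X^k$ norm stays bounded on any bounded interval on which the $X^0$ norm
  does.
\end{proof}

\subsection{Slowly Varying Majorants}
Fix a real even Schwartz function $\psi$ with $\int\psi^2=1$ and spectrum in
$[-2^{-7},2^{-7}]$. Put $\omega=\psi^2*\jb{\cdot}^{-4}$. Then $\omega$ has
spectrum in $[-2^{-6},2^{-6}]$, and
\[
  \omega(x)\approx\jb{x}^{-4},\qquad
  |\omega'|+|\omega''|+\omega*\omega\lesssim\omega .
\]
Write $\omega_N=N\omega(N\,\cdot)$. Similarly $k_N=Nk(N\,\cdot)$, where $k$
stands for any one of finitely many fixed Schwartz functions. Thus
$|k_N|\lesssim\omega_N$, and Jensen's inequality gives
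\begin{equation}
  e[k_N*f]\lesssim\omega_N*e[f].
  \label{jensen}
\end{equation}

Let $P_{\le N}$ have symbol $\phi(\xi/N)$, where $\phi$ is smooth, real, even,
equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. Set
$P_N=P_{\le N}-P_{\le N/2}$, $u_{\le N}=P_{\le N}u$ and $u_N=P_Nu$.

On $H^1(Y)$ we use the Hilbert norms
\[
  |f|_N=\big(N^2\|f\|_2^2+\|\partial_yf\|_2^2\big)^{1/2}.
\]
Applying $\|g\|_\infty\lesssim\|g\|_1+\|\partial_yg\|_1$ to $g=|f|^2$ and to
$g=|f|^3$, we get
\begin{equation}
  \|f\|_\infty\lesssim N^{-1/2}|f|_N,\qquad
  \|f\|_\infty^3\lesssim\|f\|_2^2+\|\partial_yf\|_2^2+\|f\|_4^4 .
  \label{sobolev}
\end{equation}
Given a solution $u$, define two families of nonnegative functions of $(t,x)$:
\[
  a_N=N^{-1/2}\,\omega_N*|u_N|_N,\qquad \rho_M=\omega_M*e[u_{\le M}].
\]

\begin{lemma}
  At each time, for $j=0,1,2$ and $M'\ge M$,
  \begin{gather}
    a_N(x+z)\lesssim\jb{Nz}^4a_N(x),\qquad
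    \rho_M(x+z)\lesssim\jb{Mz}^4\rho_M(x), \label{slow}\\
    |\partial_x^ju_N|_N\lesssim N^{j+1/2}a_N,\qquad
    \|u_N\|_\infty\lesssim a_N, \label{maj-a}\\
    e[u_{\le M}]\lesssim\rho_M,\qquad
    \|u_{\le M}\|_\infty\lesssim\rho_M^{1/3}, \label{maj-rho}\\
    \rho_M\lesssim(M'/M)^3\rho_{M'}. \label{compare}
  \end{gather}
\end{lemma}
\begin{proof}
  The bounds~\eqref{slow} follow from $\omega(x+z)\lesssim\jb{z}^4\omega(x)$. By
  frequency localization we may write $\partial_x^ju_N=N^jk_N*u_N$ and
  $u_{\le M}=k_M*u_{\le M}$. With~\eqref{jensen} and~\eqref{sobolev}, this
  gives~\eqref{maj-a} and~\eqref{maj-rho}. If $M'\ge2M$, then
  $u_{\le M}=P_{\le M}u_{\le M'}$, so
  $\rho_M\lesssim\omega_M*e[u_{\le M'}]$. Since
  $\omega_M\lesssim(M'/M)^3\omega_{M'}$, we obtain~\eqref{compare}.
\end{proof}

\subsection{Finite Speed for the Energy}
Suppose that $i\partial_tv+\Delta v=F(v)+G$. Substitute this into
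\[
  \partial_te[v]=2\re\int_Y\big((1+|v|^2)\bar v\,\partial_tv
  +\nabla\bar v\cdot\nabla\partial_tv\big)\,dy
\]
and integrate by parts in $y$. The result is
\begin{equation}
  \partial_te[v]+\partial_xq[v]
  =2\im\int_Y\big((1+|v|^2)\bar v\,G+\nabla\bar v\cdot\nabla G\big)\,dy,
  \label{balance}
\end{equation}
with the flux
\[
  q[v]=2\im\int_Y\big((1+|v|^2)\bar v\,\partial_xv
  +\nabla\bar v\cdot\nabla\partial_xv\big)\,dy.
\]
By Young's inequality, for every $M$,
\begin{equation}
  |q[v]|\lesssim M\big(e[v]+e[M^{-1}\partial_xv]\big).
  \label{flux}
\end{equation}

\begin{propn}
  We have
  \[
    \partial_t\rho_M+\partial_xq_M=s_M,\qquad |q_M|\le C_1M\rho_M,
  \]
  where $C_1\ge1$ is an absolute constant and $s_M$ is as follows. In the right
  side of~\eqref{balance} take $v=u_{\le M}$ and $G=P_{\le M}F(u)-F(v)$. Expand
  it multilinearly according to
  \[
    u=u_\lo+u_\hi,\qquad u_\lo=u_{\le M/64}.
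  \]
  Then $s_M$ is the convolution of $\omega_M$ with the sum of those terms that
  contain $u_\hi$ at least twice.
  \label{finite-speed}
\end{propn}
\begin{proof}
  Convolve~\eqref{balance} with $\omega_M$, and put $q_M=\omega_M*q[v]$. Since
  $M^{-1}\partial_xv=k_M*v$, the bounds \eqref{flux}, \eqref{jensen}
  and~\eqref{maj-rho} give $|q[v]|\lesssim M\rho_M$. The bound for $q_M$ follows
  from $\omega*\omega\lesssim\omega$.

  It remains to discard the terms with at most one $u_\hi$. With $P=P_{\le M}$,
  we have $G=\Gamma(u,u,u)$, where
  \[
    \Gamma(f_1,f_2,f_3)=P(f_1\bar f_2f_3)-Pf_1\,\overline{Pf_2}\,Pf_3 .
  \]
  The spectrum of $u_\lo$ lies in $|\xi|\le M/32$. So $\Gamma$ vanishes when two
  of its arguments are $u_\lo$ and the third has spectrum in $|\xi|\le M/2$.
  This removes all terms in which $\Gamma$ contains no $u_\hi$.

  Now take a term with a single $u_\hi$, which lies inside $\Gamma$. The part
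  $P_{\le M/4}u_\hi$ contributes nothing, as we just saw. The rest of $u_\hi$
  has spectrum in $|\xi|\ge M/4$, and it is multiplied by at most five low
  factors. The product has spectrum in $|\xi|\ge3M/32$, so its convolution with
  $\omega_M$ is zero.
\end{proof}

From now on $\eta$ is a fixed negative power of $2$ with $C_1\eta\le1/4$.

\section{The Linear Situation}
\label{s-lin}

Fix $N$ and a compact time interval $I$ with left endpoint $t_0$. If $w(t,x)$
takes values in $H^1(Y)$, then $\|w\|_{L^pL^r}$ denotes the norm of $|w|_N$ in
$L^p_t(I;L^r_x(\R))$.

Let $A\ge1$. We call a bounded $C^1$ function $\varrho\ge0$ on $I\times\R$ a
\emph{slow density of size $A$} if $\varrho(t,x)\lesssim\varrho(t,x')$ for
$|x-x'|\le1/N$, and
\[
  \partial_t\varrho+\partial_xq=s,\qquad |q|\le\tfrac14N\varrho,\qquad
  \|\varrho\|_{L^\infty L^1}+\|s\|_{L^1L^1}\le AN
\]
for some $q$ and $s$. Set
\[
  \|w\|_{S(I)}=\|w\|_{L^\infty L^2}+\|w\|_{L^4L^\infty}
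  +\|\varrho^{1/2}w\|_{L^2L^2}.
\]

\begin{propn}
  Let $\varrho$ be a slow density of size $A$. Suppose that
  $w\in C(I;L^2_xH^1_y)$ has spectrum in $N/4\le|\xi|\le4N$, and that
  \[
    |(i\partial_t+\Delta)w|_N\le g_1+\varrho^{1/3}g_2
  \]
  with $g_1,g_2\ge0$. Then
  \[
    \|w\|_{S(I)}\lesssim A\big(\|w(t_0)\|_{L^2}+\|g_1\|_{L^1L^2}
    +\|g_2\|_{L^{3/2}L^2}\big).
  \]
  \label{linear}
\end{propn}

We treat free waves first and then add the forcing.

\subsection{Free waves}
\begin{lemma}
  Let $\varrho$ be a slow density of size $A$, and let $f$ have spectrum in
  $|\xi|\ge N/4$. Then
  \[
    \|\varrho^{1/2}e^{it\Delta}f\|_{L^2L^2}\lesssim A^{1/2}\|f\|_{L^2}.
  \]
  \label{crossing}
\end{lemma}
\begin{proof}
  The operator $e^{it\partial_y^2}$ preserves $|\cdot|_N$. Expanding in an
  orthonormal basis, we may therefore take $f$ scalar and
  $w=e^{it\partial_x^2}f$. By density and reflection we may assume that $f$ is
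  Schwartz, with spectrum in $\xi\ge N/4$.

  Let $\Psi=N\psi(N\,\cdot)^2$, and put
  \[
    m=\Psi*|w|^2,\qquad j=\Psi*2\im(\bar w\,\partial_xw).
  \]
  Then $\partial_tm+\partial_xj=0$ and $\int m\,dx=\|f\|_{L^2}^2$. For fixed
  $(t,x)$ let $U(z)=\psi(N(x-z))w(t,z)$. Because $\psi$ is real,
  \[
    m=N\int|U|^2\,dz,\qquad j=2N\im\int\bar UU'\,dz .
  \]
  The spectrum of $U$ lies in $\xi\ge N/5$, so Plancherel's theorem gives
  $j\ge\frac25Nm$.

  Let $\Phi(t,x)=\int_{-\infty}^x\varrho(t,z)\,dz$, so that $0\le\Phi\le AN$. We
  compute
  \begin{align*}
    \frac{d}{dt}\int\Phi m\,dx
    &=\int(\varrho j-qm)\,dx+\int\Big(\int_{-\infty}^xs\,dz\Big)m\,dx\\
    &\ge\frac{3N}{20}\int\varrho m\,dx-\|s(t)\|_{L^1}\|f\|_{L^2}^2 .
  \end{align*}
  Integration over $I$ gives $\iint\varrho m\lesssim A\|f\|_{L^2}^2$. Finally,
  $\int\varrho m=\int(\Psi*\varrho)|w|^2$, and $\Psi*\varrho\gtrsim\varrho$
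  since $\varrho$ varies by a bounded factor at scale $1/N$.
\end{proof}

\subsection{Forced waves}
We need two standard results. One is the one-dimensional Strichartz estimate
$\|e^{it\Delta}f\|_{L^4L^\infty}\lesssim\|f\|_{L^2}$. Its proof from the
dispersive estimate applies without change to Hilbert-valued functions. The
other is the Christ--Kiselev lemma~\cite{CK}: if
$g\mapsto\int_I\mathcal K(t,t')g(t')\,dt'$ is bounded from $L^p(I;Z_1)$ to
$L^r(I;Z_2)$, where $Z_1,Z_2$ are Banach spaces and $p<r$, then so is the
operator obtained by restricting the integral to $t'<t$. The norm increases by
at most a factor $C(p,r)$.

\begin{proof}[Proof of Proposition~\ref{linear}]
  Let $\Pi$ be the orthogonal projection to $N/4\le|\xi|\le4N$. By
  Lemma~\ref{crossing} and the Strichartz estimate,
  \begin{equation}
    \|e^{it\Delta}\Pi f\|_{S(I)}\lesssim A^{1/2}\|f\|_{L^2}.
    \label{hom}
  \end{equation}
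  For any function $v$, H\"older's inequality gives
  \begin{equation}
    \|\varrho^{1/3}v\|_{L^3L^2}
    \le\|\varrho^{1/2}v\|_{L^2L^2}^{2/3}\|v\|_{L^\infty L^2}^{1/3}.
    \label{holder}
  \end{equation}
  Taking $v=e^{it\Delta}\Pi f$ and dualizing, we find
  \begin{equation}
    \Big\|\int_Ie^{-it'\Delta}\Pi(\varrho^{1/3}G)(t')\,dt'\Big\|_{L^2}
    \lesssim A^{1/3}\|G\|_{L^{3/2}L^2}.
    \label{dual}
  \end{equation}

  Split $(i\partial_t+\Delta)w$ pointwise as $G_1+\varrho^{1/3}G_2$ with
  $|G_i|_N\le g_i$. Apply $\Pi$, which leaves the sum unchanged, and use
  Duhamel's formula. The contributions of $w(t_0)$ and $G_1$ are bounded
  by~\eqref{hom} and Minkowski's inequality. For $G_2$, compose~\eqref{hom}
  with~\eqref{dual}. The Christ--Kiselev lemma applies because each time
  exponent in $S(I)$ exceeds $3/2$. The resulting constant is
  $O(A^{5/6})$.
\end{proof}

\section{The Lifespan Estimate}
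\label{s-life}

Fix $K\ge1$ and $u_0\in\B$ with $\E(u_0)<K$. Let $L$ be large, depending on
$u_0$ and $K$. In particular we require $\eta^3L^{2/3}\ge64$ and
\[
  \int_Je[u_0]\,dx\le KL\qquad\text{for every interval $J$ of length $L$.}
\]
Let $0\le T\le1$ with $T<T^*$. In this section implicit constants may depend on
$K$, but not on $u_0$, $L$, $T$ or any frequency.

We measure frequency $N$ on intervals of length $\lambda_N$, where
\[
  \lambda_N=\max(N,L),\qquad \kappa_N=\lambda_N/N=\max(1,L/N).
\]
For scalar functions define
\[
  \|g\|_{p,r;N}=\sup_{|J|=\lambda_N}\|g\|_{L^p_t([0,T];L^r_x(J))}.
\]
These norms are translation invariant, so convolution with an integrable kernel
is bounded on them. A \emph{window} of length $\lambda$ is a function
$\chi(x)=\omega((x-b)/\lambda)$ with $b\in\R$. If its length is $\lambda_N$,
then summing over intervals gives
\begin{equation}
  \|\chi g\|_{L^pL^r}\lesssim\|\chi^{2/3}g\|_{L^pL^r}\lesssim\|g\|_{p,r;N}.
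  \label{window}
\end{equation}
In the same way, there is an absolute constant $C_2\ge1$ such that
\begin{equation}
  \frac1{\inf_J\chi}\int\chi\,e[u_0]\,dx\le C_2KL
  \label{C2}
\end{equation}
whenever the interval $J$ and the window $\chi$ have length $L$ and the same
center.

For $N\ge1/\eta$ put
\[
  S_N=\|a_N\|_{\infty,2;N}+\|a_N\|_{4,\infty;N}
  +\|\rho_{\eta N}^{1/2}a_N\|_{2,2;N}.
\]
The bootstrap hypotheses are
\begin{align}
  \int_Je[u(t)]\,dx&\le4C_2KL &&\text{for } |J|=L,\ 0\le t\le T,
  \tag{E}\label{E}\\
  S_N&\le(L/N)^{10} &&\text{for } N\ge L.
  \tag{S}\label{S}
\end{align}

\begin{propn}
  There is $\tau=\tau(K)\in(0,1]$ with the following property. If $L$ is large
  enough in terms of $u_0$ and $K$, if $T\le\tau$, and if \eqref{E}
  and~\eqref{S} hold, then they hold with their right sides halved.
  \label{bootstrap}
\end{propn}

Assume \eqref{E} and~\eqref{S} until this proposition is proved. We record some
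immediate consequences. Since $Nu_N=k_N*\partial_xu$, we have
$|u_N|_N\lesssim\omega_N*e[u]^{1/2}$. So \eqref{E} and~\eqref{jensen} give
\begin{equation}
  \|a_N\|_{\infty,2;N}\lesssim\kappa_N^{1/2},\qquad
  \int_J\rho_M\,dx\lesssim|J|\quad\text{if }|J|\ge L.
  \label{mean}
\end{equation}
By~\eqref{slow} and~\eqref{S}, we then have the pointwise bounds
\begin{equation}
  \rho_M\lesssim ML,\qquad a_N\lesssim L^{1/2}\min(1,L/N)^9 .
  \label{crude}
\end{equation}
Writing $u=u_{\le L}+\sum_{N>L}u_N$ and using \eqref{maj-a}, \eqref{maj-rho}
and~\eqref{X0}, we deduce
\begin{equation}
  |u|\lesssim L^{2/3},\qquad \|u(t)\|_{X^0}\lesssim L^3 .
  \label{sup}
\end{equation}

\subsection{A single frequency}
Fix $N\ge L^{2/3}$, and let
\[
  M=\eta N,\qquad M_1=M/64,\qquad M_2=\eta M_1.
\]
All three are comparable to $N$. Define $\sigma=\rho_{M_2}$ and
\[
  h=\sum_{N'>M_1}\Big(\frac{N'}N\Big)^5a_{N'},\qquad
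  H=\sum_{N'>M_2}\Big(\frac{N'}N\Big)^5a_{N'} .
\]
The two thresholds are chosen so that $\sigma$ is slow relative to every
frequency in $h$, while $\sigma$ and $H$ together account for all of $u$.

\begin{lemma}
  Pointwise on $[0,T]\times\R$,
  \begin{align}
    N^{-1/2}|P_NF(u)|_N&\lesssim\sigma^{2/3}h+H^3, \label{nonlin}\\
    N^{-1}|s_M|&\lesssim\omega_M*(\sigma^{2/3}h^2+H^4). \label{source}
  \end{align}
\end{lemma}
\begin{proof}
  Split $u=u_\lo+u_\hi$ with $u_\lo=u_{\le M_1}$, as in
  Proposition~\ref{finite-speed}. Put
  \[
    [f]=\|f\|_\infty+N^{-1/2}\|\nabla f\|_2,\qquad W=\sigma^{1/3}+H.
  \]
  By~\eqref{crude} we have $\sigma\lesssim NL\le N^3$. Hence~\eqref{maj-rho}
  gives
  \[
    [u_{\le M_2}]\lesssim\sigma^{1/3}+N^{-1/2}\sigma^{1/2}\lesssim\sigma^{1/3}.
  \]
  For $N'>M_2$, \eqref{maj-a} gives
  $[u_{N'}]+N^{1/2}\|u_{N'}\|_2\lesssim(N'/N)^{1/2}a_{N'}$. Sum these bounds,
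  using~\eqref{slow} and $\jb{N'z}\lesssim(N'/N)\jb{Nz}$. We obtain
  \begin{equation}
    \begin{split}
      \big([u_\lo]+[u_\hi]\big)(x+z)&\lesssim\jb{Nz}^4W(x),\\
      \big([u_\hi]+N^{1/2}\|u_\hi\|_2\big)(x+z)&\lesssim\jb{Nz}^4h(x).
    \end{split}
    \label{factors}
  \end{equation}
  The operators $P_N$ and $P_{\le M}$ average translates against Schwartz
  kernels at scale $1/N$, and such kernels absorb every power of $\jb{Nz}$. It
  therefore suffices to estimate products of factors $f_i$, each a translate of
  $u_\lo$, $u_\hi$ or their conjugates, and we may omit those powers.

  Since $P_NF(u_\lo)=0$, every term of $P_NF(u)$ has a high factor, say $f_1$.
  By the Leibniz rule and~\eqref{factors},
  \[
    N^{-1/2}|f_1f_2f_3|_N\lesssim\big(N^{1/2}\|f_1\|_2+[f_1]\big)[f_2][f_3]
    \lesssim hW^2 .
  \]
  As $h\le H$, this proves~\eqref{nonlin}.

  By Proposition~\ref{finite-speed}, every term of $s_M$ has two high factors.
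  The terms with derivatives satisfy
  \[
    \int_Y|\nabla f_1||\nabla f_2||f_3||f_4|\,dy
    \le N[f_1][f_2][f_3][f_4]\lesssim Nh^2W^2,
  \]
  wherever the high factors are. The other terms have four or six factors and no
  derivatives. Put two high factors in $L^2(Y)$ and two further factors in
  $L^\infty(Y)$. This gives $N^{-1}h^2W^2$. Each of the at most two remaining
  factors is $O(L^{2/3})=O(N)$ by~\eqref{sup}. So these terms are also
  $O(Nh^2W^2)$, and~\eqref{source} follows.
\end{proof}

The right sides of \eqref{nonlin} and~\eqref{source} are controlled by
\[
  \alpha=\|H\|_{\infty,2;N},\qquad \beta=\|H\|_{4,\infty;N},\qquad
  \gamma=\|\sigma^{1/2}h\|_{2,2;N}.
\]
For $N'>M_2$ we have $\lambda_N\lesssim\lambda_{N'}$. For $N'>M_1$ we have
$\sigma\lesssim(N'/N)^3\rho_{\eta N'}$ by~\eqref{compare}. Hence
\begin{equation}
  \begin{gathered}
    \alpha\lesssim\sum_{N'>M_2}\Big(\frac{N'}N\Big)^5\|a_{N'}\|_{\infty,2;N'},
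    \qquad
    \beta\lesssim\sum_{N'>M_2}\Big(\frac{N'}N\Big)^5\|a_{N'}\|_{4,\infty;N'},\\
    \gamma\lesssim\sum_{N'>M_1}\Big(\frac{N'}N\Big)^7
    \|\rho_{\eta N'}^{1/2}a_{N'}\|_{2,2;N'} .
  \end{gathered}
  \label{abc}
\end{equation}
Let $\chi$ be a window of length $\lambda_N$. By \eqref{window}, \eqref{source}
and H\"older's inequality, used as in~\eqref{holder}, we have on $[0,T]$
\begin{equation}
  \begin{split}
    \|\chi H^3\|_{L^1L^2}&\lesssim T^{1/2}\alpha\beta^2,\\
    \|\chi^{2/3}\sigma^{1/3}h\|_{L^{3/2}L^2}
    &\lesssim T^{1/3}\alpha^{1/3}\gamma^{2/3},\\
    N^{-1}\|\chi s_M\|_{L^1L^1}&\lesssim\alpha^{2/3}\gamma^{4/3}+\alpha^2\beta^2 .
  \end{split}
  \label{totals}
\end{equation}

We now apply the linear estimate to
\[
  w=N^{-1/2}\chi u_N,\qquad \varrho=\chi\rho_M .
\]

\begin{lemma}
  On every interval $I\subset[0,T]$ with left endpoint $t_0$,
  \begin{multline*}
    \|w\|_{S(I)}\lesssim\big(\kappa_N+N^{-1}\|\chi s_M\|_{L^1L^1}\big)
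    \Big(\|\chi a_N(t_0)\|_{L^2}+\|\chi a_N\|_{L^1L^2}\\
    +\|\chi H^3\|_{L^1L^2}+\|\chi^{2/3}\sigma^{1/3}h\|_{L^{3/2}L^2}\Big),
  \end{multline*}
  where all time norms are taken over $I$.
  \label{one-interval}
\end{lemma}
\begin{proof}
  By Proposition~\ref{finite-speed} and the choice of $\eta$,
  \[
    \partial_t\varrho+\partial_x(\chi q_M)=\chi s_M+\chi'q_M,\qquad
    |\chi q_M|\le\tfrac14N\varrho .
  \]
  By~\eqref{mean}, $\|\varrho\|_{L^\infty L^1}\lesssim\lambda_N=\kappa_NN$.
  Since $|\chi'|\lesssim\chi/\lambda_N$, it follows that
  $\|\chi'q_M\|_{L^1L^1}\lesssim N$. In view of~\eqref{slow}, $\varrho$ is a
  slow density of size $O(\kappa_N+N^{-1}\|\chi s_M\|_{L^1L^1})$.

  The spectrum of $\chi$ lies in $|\xi|\le2^{-6}$, so that of $w$ lies in
  $N/4\le|\xi|\le4N$. Moreover
  \[
    (i\partial_t+\Delta)w
    =N^{-1/2}\big(\chi P_NF(u)+2\chi'\partial_xu_N+\chi''u_N\big).
  \]
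  Use \eqref{nonlin} for the first term, and \eqref{maj-a} with $\lambda_N\ge N$
  for the others. Since $\sigma\lesssim\rho_M$ by~\eqref{compare}, we get
  \[
    |(i\partial_t+\Delta)w|_N\lesssim\chi a_N+\chi H^3
    +\varrho^{1/3}\,\chi^{2/3}\sigma^{1/3}h .
  \]
  Now apply Proposition~\ref{linear}.
\end{proof}

Each of the three terms of $S_N$ is bounded by a constant times the supremum,
over windows, of the corresponding term of $\|w\|_{S([0,T])}$. This is clear
with $N^{-1/2}|u_N|_N$ in place of $a_N$, and the convolution with $\omega_N$ is
handled by Minkowski's inequality. In the third term a translation by $z$ costs
a factor $\jb{Mz}^2$, by~\eqref{slow}, and
$\int\omega_N(z)\jb{Mz}^2\,dz\lesssim1$.

\subsection{The case $N<L$}
To improve~\eqref{S} at $N=L$ we need space-time bounds slightly below $L$, and
the hypotheses do not provide them. We obtain them from the sublinear recursion.
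For $N\ge1/\eta$ let
\[
  D_N=1+\|a_N\|_{4,\infty;N}^4+\|\rho_{\eta N}^{1/2}a_N\|_{2,2;N}^2 .
\]

\begin{lemma}
  We have $D_N\lesssim\kappa_N^{78}$ for all $N\ge1/\eta$.
  \label{recursion}
\end{lemma}
\begin{proof}
  For $N\ge L$, \eqref{S} gives $D_N\le3$. For $N<L$, \eqref{mean}
  and~\eqref{crude} give $D_N\lesssim L^2$. Thus
  \[
    \Lambda=\sup_{N\ge1/\eta}\kappa_N^{-78}D_N
  \]
  is finite and at least $1$. If $N\le L^{2/3}$, then $L^2\le\kappa_N^6$, so the
  claim holds in that range as well.

  Let $L^{2/3}<N<L$. Write $\kappa=\kappa_N$ and $D=\sup_{N'>M_2}D_{N'}$, so
  that $D\lesssim\kappa^{78}\Lambda$. In~\eqref{abc}, use \eqref{mean} and the
  definition of $D$ for $N'<L$, and use~\eqref{S} for $N'\ge L$. This gives
  \[
    \alpha\lesssim\kappa^5,\qquad\beta\lesssim\kappa^5D^{1/4},\qquad
    \gamma\lesssim\kappa^7D^{1/2}.
  \]
  Fix a window $\chi$ of length $L$, and consider the function of time
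  \[
    \mu(t)=\|\chi H^3\|_{L^2_x}+\|\chi^{2/3}\sigma^{1/3}h\|_{L^2_x}^{3/2}
    +N^{-1}\|\chi s_M\|_{L^1_x}.
  \]
  By~\eqref{totals},
  \[
    \int_0^T\mu\,dt\lesssim\alpha\beta^2+\alpha^{1/2}\gamma
    +\alpha^{2/3}\gamma^{4/3}+\alpha^2\beta^2\lesssim\kappa^{20}D^{2/3}.
  \]
  Partition $[0,T]$ into $O(\kappa^{20}D^{2/3})$ intervals $I$ with
  $\int_I\mu\,dt\le1$. The partition depends on $\chi$, but the bound for the
  number of intervals does not.

  By~\eqref{mean} we have $\|\chi a_N(t)\|_{L^2}\lesssim\kappa^{1/2}$ at every
  time. So Lemma~\ref{one-interval} gives $\|w\|_{S(I)}\lesssim\kappa^{3/2}$ on
  each interval, and nothing accumulates from one interval to the next. Sum over
  the intervals and then take the supremum over windows. The result is
  \[
    D_N\lesssim\kappa^{6}\cdot\kappa^{20}D^{2/3}
    \lesssim\kappa^{78}\Lambda^{2/3}.
  \]
  Therefore $\Lambda\lesssim\Lambda^{2/3}$, and so $\Lambda\lesssim1$.
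\end{proof}

\subsection{The case $N\ge L$}
At these frequencies the shortness of the time interval is enough to close the
argument.

\begin{proof}[Proof of Proposition~\ref{bootstrap}]
  Let $N\ge L$, and put $\delta=(L/N)^{10}$. Every $N'>M_2$ satisfies
  $S_{N'}\lesssim(L/N')^{10}$. For $N'\ge L$ this is~\eqref{S}. For $N'<L$ we
  have $\kappa_{N'}\lesssim1$, and it follows from Lemma~\ref{recursion}
  and~\eqref{mean}. Hence \eqref{abc} gives
  $\alpha+\beta+\gamma\lesssim\delta\le1$.

  Apply Lemma~\ref{one-interval} with $I=[0,T]$. By~\eqref{totals}, the first
  factor in its bound is $O(1)$, and we obtain
  \[
    S_N\lesssim\sup_\chi\|\chi a_N(0)\|_{L^2}+T^{1/3}\delta .
  \]
  Since $u_0\in\B$, the first term is at most
  $C(u_0)N^{-11}\le C(u_0)L^{-1}\delta$. So $S_N\le\delta/2$ if $\tau$ is small
  in terms of $K$, and $L$ is large in terms of $u_0$ and $K$.

  We turn to~\eqref{E}. Write
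  \[
    L^{-1}\partial_xu=k_L*u+\zeta,\qquad \zeta=L^{-1}\sum_{N>L}\partial_xu_N,
  \]
  and let $|J|=L$. By \eqref{maj-a}, \eqref{S} and~\eqref{crude},
  \[
    \int_J\|\zeta\|_2^2\,dx\lesssim L^{-1},\qquad
    \int_J\|\nabla\zeta\|_2^2\,dx\lesssim L,\qquad |\zeta|\lesssim L^{1/2}.
  \]
  Thus $\int_Je[\zeta]\,dx\lesssim L$. Now \eqref{flux} with $M=L$, together
  with \eqref{jensen} and~\eqref{E}, gives $\int_J|q[u]|\,dx\lesssim L^2$.

  Let $\chi$ be the window of length $L$ with the same center as $J$.
  By~\eqref{balance} with $G=0$,
  \[
    \Big|\frac d{dt}\int\chi\,e[u]\,dx\Big|
    =\Big|\int\chi'q[u]\,dx\Big|\lesssim L .
  \]
  With~\eqref{C2} this yields $\int_Je[u(t)]\,dx\le C_2KL+C(K)TL$. The right
  side is at most $2C_2KL$ when $\tau$ is small in terms of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifespan}]
  Take $\tau$ and $L$ as in Proposition~\ref{bootstrap}. For large $L$, the
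  bounds \eqref{E} and~\eqref{S} hold at $T=0$. On compact subintervals of
  $[0,T^*)$ we have $u\in C^1_t\B$. There $\rho_M$ is bounded uniformly in $M$,
  and $a_N$ decays faster than any power of $N$, uniformly in $(t,x)$. So the
  supremum of the left side of~\eqref{E} is continuous in $T$, and so is
  $\sup_{N\ge L}(N/L)^{10}S_N$.

  By Proposition~\ref{bootstrap} and continuity, \eqref{E} and~\eqref{S} hold
  for every $T\le\tau$ with $T<T^*$. By~\eqref{sup}, $\|u(t)\|_{X^0}$ is bounded
  uniformly over these times. Proposition~\ref{local} therefore excludes
  $T^*\le\tau$.
\end{proof}

\section{Applications to Global Solutions}
\label{s-app}

\subsection{Proof of Global Well-Posedness}
The scale $L$ in the last section depends on the solution, and it may grow each
time Theorem~\ref{lifespan} is applied. This does no harm, because the time step
stays the same.

\begin{proof}[Proof of Theorem~\ref{gwp}]
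  Let $t<T^*$. The flux $q[u]$ is bounded on $[0,t]\times\R$,
  and~\eqref{balance} gives
  \[
    \Big|\int_b^{b+L}\big(e[u(t)]-e[u_0]\big)\,dx\Big|
    \le2t\sup_{[0,t]\times\R}|q[u]|
  \]
  for all $b$ and $L$. Dividing by $L$ and letting $L\to\infty$ shows that
  $\E(u(t))=\E(u_0)$.

  Put $K=\E(u_0)+1$. Theorem~\ref{lifespan}, applied to the datum $u(t)$, gives
  $T^*>t+\tau(K)$ for every $t<T^*$. Hence $T^*=\infty$. Negative times are
  covered by the symmetry $u(t)\mapsto\bar u(-t)$. Uniqueness and continuous
  dependence are part of Proposition~\ref{local}.
\end{proof}

\subsection{Almost periodic solutions}
We use Bochner's criterion: a bounded continuous function is almost periodic if
and only if its translates form a precompact set in $L^\infty$.

\begin{proof}[Proof of Theorem~\ref{ap}]
  The translates of $u_0$ are precompact in $L^\infty$ and bounded in $\B$. By
  the interpolation inequalities between $C^k$ norms, they are precompact in
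  $\B$. The map $u_0\mapsto u(t)$ is continuous on $\B$ and commutes with
  translations. So the translates of $u(t)$ are precompact in $\B$, and hence in
  $L^\infty$.
\end{proof}

\end{document}
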